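# Localization and completeness of eigenvectors for random complex doubly infinite Jacobi matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Anderson localization for complex doubly infinite Jacobi matrices with independent identically distributed entries. The distribution is compactly supported and nonconstant. It may be singular, and the disorder may be arbitrarily weak. Almost surely, the eigenvectors decay exponentially and are complete in $\ell^2(\mathbb Z)$, and every eigenvalue is algebraically simple. The normalized eigenvectors form a Riesz basis only when the matrix is an affine function of a self-adjoint one. For non-symmetric tridiagonal matrices, we compute the mean dimension of the space spanned by the localized eigenvectors. The complex Anderson–Bernoulli, Feinberg–Zee, and Hatano–Nelson models serve as examples.

## 1. Introduction

In [18], Štampach studied operators acting on $\ell^2(\mathbb Z)$ by
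$$(Ju)(x)=w_{x-1}u(x-1)+\lambda_xu(x)+w_xu(x+1),\tag{1}$$
where $\lambda_x\in\mathbb C$ and $w_x\in\mathbb C\setminus\{0\}$. Under a summability condition, he identified the isolated eigenvalues and their algebraic multiplicities through the zeros of a characteristic function. One motivation was to decide whether $J$ can be diagonalized. He showed that an eigenvector with $\sum_x\psi(x)^2=0$ is an obstruction, and he left the basis properties of the eigenvectors aside.

The aim of this article is to settle the diagonalization problem for random matrices. Here the eigenvalues are not isolated, and the spectrum can have interior points. Our only assumption is the following.

**(A)** *The pairs $(\lambda_x,w_x)$ are independent and identically distributed, their law has compact support in $\mathbb C\times(\mathbb C\setminus\{0\})$, and $(\lambda_0,w_0^2)$ is not almost surely constant.*

For real potentials, the existence of a basis of exponentially decaying eigenvectors is the classical localization theorem. It was proved by Kunz and Souillard [15] for regular distributions and by Carmona, Klein, and Martinelli [3] for singular ones. The known proofs use the spectral theorem to pass from estimates on solutions to completeness. With complex entries this step is unavailable, and it is not evident that $J$ has any eigenvalues.

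The closest earlier work is that of Goldsheid and Khoruzhenko [10], who found the limiting eigenvalue distribution $\nu$ of the finite sections. Goldsheid and Sodin [11] described the real eigenvalues of finite Hatano–Nelson matrices with a real potential. Davies [5] gave a particular random model whose eigenvectors are not a basis. The theory of Haagerup and Schultz [12] supplies invariant subspaces for operators in finite factors, but no eigenvectors. To our knowledge, completeness was not known for the complex Anderson–Bernoulli model or for the Feinberg–Zee matrix [7].

The main result is Theorem 10. It says that, under (A) and with probability one, the eigenvectors of $J$ are complete and decay at the rate given by the Lyapunov exponent, while the eigenvalues are algebraically simple and distributed according to $\nu$. In particular, $J$ is quasi-similar to a diagonal operator. Theorem 14 shows that "quasi-similar" can be replaced by "similar" only in the self-adjoint case, up to an affine map.

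Section 2 contains estimates for finite sections. It adapts the large deviation approach of [2, 14] and the two-interval argument of [6]. Section 3 excludes Jordan chains. The plan there, to bound the multiplicity and then use the randomness of distant coefficients, resembles the one used by Michelen and Yakir [17] for double zeros of random power series. In Section 4 we replace the spectral theorem by a continuation of Riesz projections through all scales, followed by a dimension count. Section 5 treats similarity, and Section 6 treats non-symmetric matrices and examples.

## 2. Characteristic polynomials and random Jacobi matrices

This section shows that the Green function of a finite section decays unless the spectral parameter is exponentially close to an eigenvalue. It also shows that this closeness does not occur for two disjoint sections at once. We assume (A) throughout. The probability space $\Omega$ is the compact space of sequences with values in the support, and $C,c$ denote positive constants which may change from line to line.

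### 2.1. The Jacobi operator and its transfer matrices

The operator $J$ is bounded, and it is symmetric for the bilinear form $u\cdot v=\sum_xu(x)v(x)$. Put $\hat u(x)=(u(x),w_{x-1}u(x-1))^T$. The difference equation $Ju=zu$ is equivalent to $\hat u(x+1)=M_x(z)\hat u(x)$, where
$$M_x(z)=\frac1{w_x}\begin{pmatrix}z-\lambda_x&-1\\ w_x^2&0\end{pmatrix}\in SL_2(\mathbb C).$$
For an integer interval $I=[a,b]$, let $T_I=M_b\cdots M_a$, and write $T_n=T_{[1,n]}$. The Lyapunov exponent is
$$L(z)=\lim_{n\to\infty}n^{-1}\,\mathbb E\log\|T_n(z)\|.$$

Let $J_I$ be the section of $J$ on $I$, let $\sigma(I)$ be its spectrum, and let $G_I(z)=(J_I-z)^{-1}$. Finite matrices are extended by zero to $\ell^2(\mathbb Z)$. The upper left entry of $T_I$ is the normalized characteristic polynomial
$$d_I(z)=\det(z-J_I)\Big/\prod_{x\in I}w_x,\qquad d_\emptyset=1.$$
By Cramer's rule,
$$G_I(x,y)=G_I(y,x)=-\frac{d_{[a,x-1]}\,d_{[y+1,b]}}{w_y\,d_I},\qquad a\le x\le y\le b.\tag{2}$$
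If $x\in I\subset I'$ and $Ju=zu$ on $I$, then
$$u(x)=-\sum_{p,q}G_I(x,p)J(p,q)u(q),\tag{3}$$
$$G_{I'}(x,y)=G_I(x,y)-\sum_{p,q}G_I(x,p)J(p,q)G_{I'}(q,y),\tag{4}$$
whenever the resolvents exist. The sums run over the two pairs of neighbours $p\in I$, $q\notin I$.

We use two published results.

**(F)** (Furstenberg [8]; see [1, Chap. 4] for complex matrices.) *Let $M$ be a bounded random element of $SL_2(\mathbb C)$. Suppose that the group generated by its support is unbounded and preserves no nonempty finite subset of the projective line. Then the Lyapunov exponent is positive, and it equals $\int\mathbb E\log(\|Mu\|/\|u\|)\,d\pi(u)$ for every stationary probability measure $\pi$ on the projective line.*

**(GK)** (Goldsheid and Khoruzhenko [10, Thm. 1.1].) *Almost surely, the normalized eigenvalue counting measures of $J_{[1,n]}$ converge weakly to a nonrandom probability measure $\nu$ without atoms.*

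To obtain (GK), apply the cited theorem to the matrix with independent rows $(1,\lambda_x,w_x^2)$, whose sections have the same characteristic polynomials as those of $J$.

We measure distance on the projective line by $\angle(u,v)=|\det(u,v)|/(\|u\|\|v\|)$.

**Lemma 1.** *There is a set $\mathcal E$ of at most four points such that $M_0(z)$ satisfies the hypotheses of (F) for $z\notin\mathcal E$. For every compact $K\subset\mathbb C\setminus\mathcal E$, there is $\delta>0$ such that*
$$\mathbb P\big(\angle(T_3(z)u,v)\le\delta\big)\le1-\delta\qquad\text{for all }z\in K,\ u,v\ne0.\tag{5}$$

*Proof.* Choose points $(\lambda,w)$ and $(\lambda',w')$ of the support with $(\lambda,w^2)\ne(\lambda',w'^2)$. They give the Möbius map $h(\xi)=(z-\lambda-\xi^{-1})/w^2$ and the analogous map $h'$. The map
$$h'h^{-1}(\xi)=(w^2\xi+\lambda-\lambda')/w'^2$$
is independent of $z$ and is not the identity.

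If $w'/w$ is real, this map generates an unbounded group. Otherwise, the traces $(z-\lambda)/w$ and $(z-\lambda')/w'$ are both real for at most one $z$, and for every other $z$ the group generated by $h,h'$ is unbounded.

A finite set preserved by an unbounded group has at most two points. For $z\ne\lambda,\lambda'$ the traces are nonzero, so neither map interchanges two points. A common fixed point must differ from $0$ and $\infty$, so it is the unique finite fixed point $\xi_0$ of $h'h^{-1}$. This forces $z=\lambda+w^2\xi_0+\xi_0^{-1}$. The first claim follows.

Let $z\notin\mathcal E$, and suppose that the direction of $T_3(z)u$ is almost surely constant. Then $h$ and $h'$ agree at $u$, $hu$, and $h^2u$. Two of these points must coincide, which gives a finite set preserved by both maps. This is impossible. Hence the continuous function $\mathbb E\,\angle(T_3(z)u,v)$ is positive. It has a positive minimum over $z\in K$ and unit vectors $u,v$, and (5) follows because $\angle\le1$. ∎

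### 2.2. Large deviations

**Lemma 2.** *The function $L$ is positive and continuous on $\mathbb C\setminus\mathcal E$. For every compact $K\subset\mathbb C\setminus\mathcal E$ and $\varepsilon>0$,*
$$\mathbb P\big(\|T_n(z)\|>e^{(L(z)+\varepsilon)n}\text{ for some }z\in K\big)\le Ce^{-cn},\tag{6}$$
$$\sup_{z\in K}\mathbb P\big(|d_{[1,n]}(z)|<e^{(L(z)-\varepsilon)n}\big)\le Ce^{-cn}.\tag{7}$$

*Proof.* Positivity follows from (F). Let $z_k\to z\notin\mathcal E$ and $n_k\to\infty$, and let $u_k$ be unit vectors. Average the laws of the directions of $T_j(z_k)u_k$ over $0\le j<n_k$. Every weak limit of these averages is stationary for $M_0(z)$. By (F),
$$n_k^{-1}\,\mathbb E\log\|T_{n_k}(z_k)u_k\|\to L(z).$$
Letting $n_k$ grow fast enough shows that $L$ is continuous. It then follows that $n^{-1}\mathbb E\log\|T_n(z)u\|\to L(z)$ uniformly for $z\in K$ and $\|u\|=1$.

Split $T_n$ into blocks of a large fixed length $m$. The increments of $\log\|T_{jm}(z)u\|$ are bounded, and their conditional means are within $\varepsilon m/3$ of $mL(z)$. Azuma's inequality gives, uniformly in $z$ and $u$,
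$$\mathbb P\big(\big|\log\|T_n(z)u\|-nL(z)\big|>\varepsilon n\big)\le Ce^{-cn}.\tag{8}$$
The same holds for $T_n^T$, since $M^T$ is conjugate to $M^{-1}$ by a matrix independent of $M\in SL_2(\mathbb C)$.

By (8), there is $m$ with $\mathbb E\log\|T_m(z)\|\le(L(z)+\varepsilon/5)m$ on $K$. Cover $K$ by finitely many sets on which $L$ and $m^{-1}\log\|T_m\|$ oscillate by at most $\varepsilon/5$, for every configuration. Submultiplicativity and Hoeffding's inequality, applied at one point of each set, give (6).

For (7), we may assume $\varepsilon<\min_KL$. Write $T_n=(t_{ij})$. Outside an exponentially unlikely event, the first row and the first column have norm at least $e^{(L-\varepsilon)n}$, and $|t_{22}|\le e^{(L+\varepsilon)n}$. Then either $|t_{11}|\ge\frac12e^{(L-\varepsilon)n}$ or $|t_{12}t_{21}|\ge\frac14e^{2(L-\varepsilon)n}$. Since $t_{11}t_{22}=1+t_{12}t_{21}$, both cases give $|t_{11}|\ge e^{(L-4\varepsilon)n}$ for large $n$. As $\varepsilon$ is arbitrary, (7) follows. ∎

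### 2.3. The Green function and the decay of solutions

**Proposition 3.** *Fix a compact $K\subset\mathbb C\setminus\mathcal E$, an integer $A\ge1$, and $\varepsilon>0$. There is $\kappa>0$ such that, almost surely, the following claims hold for all large $n$, all intervals $I,I'\subset[-An,An]$, and all $z\in K$.*

i) $\|T_I(z)\|\le e^{L(z)|I|+\varepsilon n}$.

ii) *If $|I|\ge n$ and $\operatorname{dist}(z,\sigma(I))\ge e^{-\kappa n}$, then $|G_I(x,y;z)|\le e^{\varepsilon n-L(z)|x-y|}$ for all $x,y$.*

iii) *If $I$ and $I'$ are disjoint and have length at least $n$, then $z$ is not within $e^{-\kappa n/2}$ of both $\sigma(I)$ and $\sigma(I')$.*

*Proof.* There are only polynomially many intervals, so exponential probability bounds suffice for the Borel–Cantelli lemma. Let $K_1\subset\mathbb C\setminus\mathcal E$ be a compact neighbourhood of $K$.

If $|I|/n$ is small enough, claim (i) follows from the deterministic bound $\|T_I\|\le e^{C|I|}$. For the other intervals it follows from (6).

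For (ii), put
$$X_I=\{z\in K_1:\ |d_I(z)|<e^{L(z)|I|-\varepsilon n/5}\}.$$
By (7) and Fubini's theorem, the expected area of $X_I$ is at most $Ce^{-c_0n}$. Almost surely, therefore, all these areas are eventually at most $e^{-c_0n/2}$. Take $\kappa=c_0/5$. The disc of radius $e^{-\kappa n}/|I|$ about $z$ then contains a point $z'\in K_1\setminus X_I$. If $\operatorname{dist}(z,\sigma(I))\ge e^{-\kappa n}$, factoring the polynomial gives
$$|d_I(z')|\le(1+1/|I|)^{|I|}|d_I(z)|\le e\,|d_I(z)|.$$
By uniform continuity of $L$, we get $|d_I(z)|\ge e^{L(z)|I|-2\varepsilon n/5}$. Insert this into (2) and use (i) with $\varepsilon/5$.

For (iii), fix $\zeta\in K_1$, and choose $\eta>0$ with $3\eta(2A+1)<\kappa/2$. By (6) on a neighbourhood of $K_1$, outside an exponentially unlikely event we have $|d_{I'}|\le e^{(L(\zeta)+2\eta)|I'|}$ on a disc of fixed radius about $\zeta$. If also $\operatorname{dist}(\zeta,\sigma(I'))\le2e^{-\kappa n/2}$, Cauchy's estimate gives
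$$|d_{I'}(\zeta)|\le Ce^{-\kappa n/2}e^{(L(\zeta)+2\eta)|I'|}<e^{(L(\zeta)-\eta)|I'|}.$$
By (7), we conclude that $\mathbb P(\operatorname{dist}(\zeta,\sigma(I'))\le2e^{-\kappa n/2})\le Ce^{-cn}$ uniformly on $K_1$. Since $J_I$ and $J_{I'}$ are independent, this bound can be applied conditionally to each $\zeta\in\sigma(I)\cap K_1$. ∎

From now on, we work on an event of probability one on which Proposition 3 holds for all $A$, all $\varepsilon$, and a sequence of compact sets exhausting $\mathbb C\setminus\mathcal E$. Countably many values of $\varepsilon$ suffice for this.

**Proposition 4.** *Almost surely, the following holds for every $z\notin\mathcal E$ and every nonzero solution of $Ju=zu$. As $|x|\to\infty$,*
$$e^{-(L(z)+o(1))|x|}\le\|\hat u(x)\|\le e^{(L(z)+o(1))|x|}.\tag{9}$$
*If $|u(x)|\le Ce^{b|x|}$ for some $0\le b<L(z)$, then $|x|^{-1}\log\|\hat u(x)\|\to-L(z)$.*

*Proof.* The bounds (9) follow from Proposition 3(i), because $\|T_I^{-1}\|=\|T_I\|$.

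Write $L=L(z)$. Take $\varepsilon<L-b$, an integer $N>4L/(L-b)$, and $A=N^2$. If $\operatorname{dist}(z,\sigma([-n,n]))\ge e^{-\kappa n}$, then (3) gives $|u(0)|+|u(1)|\le Ce^{(\varepsilon+b-L)n}$. This is impossible for large $n$. Hence, by Proposition 3(iii), claim (ii) applies to $I=[n+1,N^2n]$. For $Nn\le x\le2Nn$, formula (3) yields
$$|u(x)|\le Ce^{\varepsilon n}\left(e^{-L(x-n)+bn}+e^{Lx-(L-b)N^2n}\right)\le Ce^{-L(1-3/N)x}.$$
These ranges cover all large $x$. Negative $x$ are treated in the same way, and $N$ can be arbitrarily large. ∎

## 3. Random Jacobi matrices and the algebraic multiplicity

Every eigenvalue of $J$ has geometric multiplicity one, because the Wronskian of two square summable solutions vanishes. The purpose of this section is to show that, almost surely, there are no Jordan chains either.

### 3.1. Preliminaries

A *chain* of length $m$ at $z$ is a sequence $\psi_0,\dots,\psi_{m-1}\in\ell^2(\mathbb Z)$ with $\psi_0\ne0$ and $(J-z)\psi_j=\psi_{j-1}$, where $\psi_{-1}=0$. By symmetry of $J$, the product $\psi_i\cdot\psi_j$ depends only on $i+j$ and vanishes for $i+j<m-1$. Consequently,
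$$|\det(\psi_i\cdot\psi_j)|=|\psi_0\cdot\psi_{m-1}|^m.\tag{10}$$
In particular, an eigenvalue whose eigenvector satisfies $\psi\cdot\psi\ne0$ has no chain of length two, so it is algebraically simple.

**Lemma 5.** *Almost surely, every eigenvector $\psi_0$ with eigenvalue $z\notin\mathcal E$ begins a finite chain such that $\psi_0\cdot\psi_{m-1}\ne0$ and*
$$|\psi_j(x)|\le e^{-(L(z)-o(1))|x|},\qquad 0\le j<m.\tag{11}$$

*Proof.* Proposition 4 gives (11) for $j=0$. Let $\chi$ be a second solution, normalized by $w_x(\psi_0(x)\chi(x+1)-\psi_0(x+1)\chi(x))=1$. Suppose that a chain satisfying (11) ends with a vector $f$ such that $\psi_0\cdot f=0$. Variation of constants gives a solution of $(J-z)u=f$, namely
$$u(x)=-\chi(x)\sum_{k>x}\psi_0(k)f(k)-\psi_0(x)\sum_{0<k\le x}\chi(k)f(k).$$
For $x<0$, the last sum means $-\sum_{x<k\le0}$. The first sum also equals $-\sum_{k\le x}\psi_0(k)f(k)$. Hence (9) shows that $u$ satisfies (11) at both ends, and the chain can be extended.

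It remains to bound the length $m$ of such a chain. Use Proposition 3 with $A=1$, $\varepsilon\le L(z)/3$, and $K$ a neighbourhood of $z$. Put $I=[-n,n]$. By comparing areas, we find $t$ with $|t|\le ne^{-\kappa n}$ and $\operatorname{dist}(z+t,\sigma(I))\ge e^{-\kappa n}$. The vector $\varphi=\sum_{j<m}t^j\psi_j$ satisfies $(J-z-t)\varphi=-t^m\psi_{m-1}$. Restricting to $I$ and applying $G_I(z+t)$, we obtain
$$\|\varphi|_I\|\le Cne^{\varepsilon n}\left(|t|^m+e^{-2L(z)n/3}\right).$$
The left side tends to $\|\psi_0\|$ as $n\to\infty$. Therefore $m\le\varepsilon/\kappa$. ∎

### 3.2. The multiplicity theorem

**Theorem 6.** *Almost surely, every eigenvector $\psi$ of $J$ with eigenvalue outside $\mathcal E$ satisfies $\psi\cdot\psi\ne0$.*

*Proof.* Suppose the contrary. We show that a chain survives a distant change of the entries only if the change satisfies a condition whose probability is bounded away from one.

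1) By Proposition 4, Lemma 5, and countable subadditivity, there are $m\ge2$, $\alpha>0$, $R>1$, and a compact $K\subset\mathbb C\setminus\mathcal E$ with the following property. With positive probability, $J$ has a chain of length $m$ at some $z\in K$ such that, for all $x$ and $j$,
$$|\psi_j(x)|\le Re^{-\alpha|x|},\qquad\|\hat\psi_0(x)\|\ge R^{-1}e^{-3\alpha|x|/2},\qquad|\psi_0\cdot\psi_{m-1}|\ge R^{-1}.\tag{12}$$
Indeed, for each $z$ one can take a rational $\alpha$ with $\alpha<L(z)<3\alpha/2$.

The set of all such tuples $(\omega,z,\psi_0,\dots,\psi_{m-1})$ is compact in $\Omega\times K\times\ell^2(\mathbb Z)^m$. By (10), it can be covered by finitely many compact pieces such that, for any two tuples in the same piece, the matrix $B_{ij}=\psi_i\cdot\psi'_j$ has $|\det B|\ge R^{-m}/2$. The projection $E\subset\Omega$ of one of these pieces has positive probability.

2) Let $\omega,\omega'\in E$ differ only at the sites $n,n+1,n+2$, where $n$ is large. Choose corresponding tuples in the piece, and put $\eta=z'-z$. All constants below are independent of $n$ and of these choices.

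By (12), the matrix $V_{ij}=\psi_i\cdot(J'-J)\psi'_j$ is $O(e^{-2\alpha n})$. The chain equations give
$$V_{ij}=\eta B_{ij}+B_{i,j-1}-B_{i-1,j},\qquad\text{that is,}\qquad V=\eta B+BN-N^TB,$$
where $N$ is the nilpotent Jordan block. Multiplying by $B^{-1}$ and taking the trace, we get $m\eta=\operatorname{tr}(VB^{-1})$. Since $m\ge2$, we also have $B_{00}=\eta B_{10}-V_{10}$. Thus
$$\eta=O(e^{-2\alpha n}),\qquad\psi_0\cdot\psi_0'=O(e^{-2\alpha n}).\tag{13}$$

The Wronskian $W(x)=\det(\hat\psi_0(x),\hat\psi'_0(x))$ vanishes at $\pm\infty$. Here $\hat\psi_0'$ is formed with the entries of $J'$. For $x\notin[n,n+2]$,
$$W(x+1)-W(x)=-\eta\,\psi_0(x)\psi_0'(x).$$
Summing from the left and from the right, we find
$$W(n)=-\eta\Big(\psi_0\cdot\psi_0'-\sum_{x\ge n}\psi_0(x)\psi_0'(x)\Big),\qquad W(n+3)=\eta\sum_{x\ge n+3}\psi_0(x)\psi_0'(x).$$
By (13), both are $O(e^{-4\alpha n})$. The lower bound in (12) now gives $\angle(\hat\psi_0(x),\hat\psi_0'(x))=O(e^{-\alpha n})$ for $x=n$ and $x=n+3$. Since $\hat\psi_0'(n+3)=T'_{[n,n+2]}(z')\hat\psi_0'(n)$, and since this transfer matrix and its $z$-derivative are uniformly bounded,
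$$\angle\big(T'_{[n,n+2]}(z)\hat\psi_0(n),\ \hat\psi_0(n+3)\big)=O(e^{-\alpha n}).\tag{14}$$

3) Fix $\omega\in E$ together with its tuple, and resample the three sites. By (5), condition (14) has probability at most $1-\delta$ once $n$ is large. Hence $\mathbb P(E\mid\mathcal F_n)\le1-\delta$, where $\mathcal F_n$ is generated by all the other sites. On the other hand, $\mathcal F_n$ contains the $\sigma$-algebra of the sites $x<n$, so $\mathbb P(E\mid\mathcal F_n)\to1_E$ in $L^2$. This contradicts $\mathbb P(E)>0$. ∎

## 4. Completeness of eigenvectors

So far, we have not shown that any eigenvector exists. In this section we construct enough eigenvectors to exhaust the space.

### 4.1. Preliminaries

Let $\mathcal M\subset\ell^2(\mathbb Z)$ be a random closed subspace which is covariant under shifts, and let $Q$ be the orthogonal projection onto it. With $\{e_x\}$ the standard basis, the *mean dimension* of $\mathcal M$ is
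$$\operatorname{Dim}\mathcal M=\mathbb E\langle e_0,Qe_0\rangle\in[0,1].$$
If $\operatorname{Dim}\mathcal M=1$, then almost surely $Qe_x=e_x$ for all $x$, so $\mathcal M=\ell^2(\mathbb Z)$. The next lemma is an application of the mass transport principle [16, Chap. 8].

**Lemma 7.** *Let $(\varphi_k,\chi_k,x_k)$ be a countable, measurable, shift-covariant random family. Suppose that $x_k\in\mathbb Z$, that $\varphi_k$ and $\chi_k$ decay exponentially, and that $\varphi_k\cdot\chi_l=\delta_{kl}$. Then*
$$\operatorname{Dim}\overline{\operatorname{span}}\{\varphi_k\}=\mathbb E\,\#\{k:x_k=0\}.$$

*Proof.* By monotone convergence, we may fix $R$ and keep only the indices with $|\varphi_k(x)|+|\chi_k(x)|\le Re^{-|x-x_k|/R}$ for all $x$. The vectors $\varphi_k$ with a given $x_k$ then lie in a compact set. They are uniformly separated, because $(\varphi_k-\varphi_l)\cdot\chi_k=1$ for $l\ne k$. So their number is at most a constant $C_R$.

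By Schur's test, the matrices $\Phi$ and $X$ with columns $\varphi_k$ and $\chi_k$ have norms bounded in terms of $R$. Since $X^T\Phi=1$, the same is true of $\Phi^+=(\Phi^*\Phi)^{-1}\Phi^*$. We have $\Phi\Phi^+=Q$ and $\Phi^+\Phi=1$. The covariant kernel
$$F(x,y)=\sum_{k:\,x_k=y}\Phi(x,k)\Phi^+(k,x)$$
is bounded by $Ce^{-|x-y|/R}$. It satisfies $\sum_yF(0,y)=\langle e_0,Qe_0\rangle$ and $\sum_xF(x,0)=\#\{k:x_k=0\}$. Now sum the equality $\mathbb EF(0,y)=\mathbb EF(-y,0)$ over $y$. ∎

The *centre* of an eigenvector is the leftmost point at which its modulus is maximal. Let $z_k$ be the eigenvalues of $J$ outside $\mathcal E$, with centres $x_k$ and eigenvectors normalized by $\psi_k(x_k)=1$. We have $\psi_k\cdot\psi_l=0$ for $k\ne l$ by symmetry, and $\psi_k\cdot\psi_k\ne0$ by Theorem 6. The family is therefore countable, and the Lusin–Novikov theorem provides a measurable enumeration.

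For a Borel set $O\subset\mathbb C$, put $\mathcal M(O)=\overline{\operatorname{span}}\{\psi_k:z_k\in O\}$. Lemma 7 shows that
$$\mu(O):=\operatorname{Dim}\mathcal M(O)=\mathbb E\,\#\{k:z_k\in O,\ x_k=0\}\tag{15}$$
defines a measure of total mass at most one.

### 4.2. Continuation of Riesz projections

Fix a compact $K\subset\mathbb C\setminus\mathcal E$ and an integer $A\ge2$. Put $\gamma=\min_KL$, and fix $\varepsilon\le\gamma/10$. Take $\kappa$ from Proposition 3, applied with $2A+6$ in place of $A$. Define
$$\Gamma_n=[-An,An],\qquad\Lambda_n=[-(A+3)n,(A+3)n],\qquad r_n=e^{-2\kappa n/3}.$$
We write $P_n(U)$ for the Riesz projection of $J_{\Lambda_n}$ associated with its eigenvalues in $U$. It is a symmetric matrix.

**Definition 8.** A radius $r\in[r_n,2r_n]$ is *good* for a finite set $Z\subset\mathbb C$ if no two of the circles of radius $r$ centred in $Z$ are tangent, and all of them are at distance at least $e^{-\kappa n}$ from $\sigma(\Lambda_n)\cup\sigma(\Lambda_{2n})$.

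A set $U$ is *$n$-admissible* if $\overline U\subset K$ and $U$ is a union of at most $|\Lambda_n|$ open discs with a common good radius, whose centres are within $e^{-\kappa n}$ of $\sigma(\Gamma_n)$.

If $\#Z=O(n)$ and $n$ is large, a good radius exists, since the excluded radii have measure $O(n^2e^{-\kappa n})=o(r_n)$. The total length of the circles is then less than one.

**Proposition 9.** *Almost surely, for all large $n$ and every $n$-admissible set $U$, there is an operator $P$ with*
$$\operatorname{Ran}P\subset\mathcal M(K),\qquad\|P-P_n(U)\|\le2e^{-\gamma n/2}.$$

*Proof.* 1) We first show that
$$\|P_{2n}(U)-P_n(U)\|\le e^{-\gamma n/2}.\tag{16}$$
Let $\Lambda$ be $\Lambda_n$ or $\Lambda_{2n}$, and let $I$ be a component of $\Lambda\setminus\Gamma_n$. Every point of $\overline U$ is within $e^{-\kappa n/2}$ of $\sigma(\Gamma_n)$. By Proposition 3(iii), $G_I$ is holomorphic near $\overline U$ and obeys the bound of Proposition 3(ii) on all of $\overline U$. The function $G_\Lambda$ obeys that bound on $\partial U$.

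Let $x\in I$ with $|x|\ge(A+1)n$, and integrate (4), with $I'=\Lambda$, over $\partial U$. The first term contributes zero. In the sum, only the inner endpoint $p$ of $I$ contributes, and $|x-p|\ge n-1$. Hence the entries of both projections are $O(e^{(2\varepsilon-\gamma)n})$ if $|x|\ge(A+1)n$. By symmetry, the same holds if $|y|\ge(A+1)n$.

If $|x|,|y|<(A+1)n$, apply (4) to $\Lambda_n\subset\Lambda_{2n}$. It shows that $G_{\Lambda_{2n}}(x,y)-G_{\Lambda_n}(x,y)=O(e^{(2\varepsilon-\gamma)n})$ on $\partial U$. The matrices have size $O(n)$, so (16) follows.

2) Next, we show that each $z\in\sigma(\Lambda_{2n})\cap U$ is within $e^{-2\kappa n}$ of $\sigma(\Gamma_{2n})$. Let $\varphi$ be a corresponding eigenvector of $J_{\Lambda_{2n}}$ with $\max|\varphi|=1$. Formula (3) on the components of $\Lambda_{2n}\setminus\Gamma_n$ gives $|\varphi(x)|<1$ for $|x|\ge(A+1)n$. So the maximum is attained at some $x_0$ with $|x_0|<(A+1)n$. If the claim failed, then (3) on $\Gamma_{2n}$ and Proposition 3(ii) at scale $2n$ would give
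$$1=|\varphi(x_0)|\le Ce^{2\varepsilon n-\gamma(A-1)n}<1.$$

Let $U_1$ be the union of the discs centred in $\sigma(\Lambda_{2n})\cap U$, with a radius which is good at scale $2n$. These centres are at distance at least $e^{-\kappa n}$ from $\partial U$, whereas $2r_{2n}=2e^{-4\kappa n/3}$. Hence $\overline{U_1}\subset U$. It follows that $U_1$ is $2n$-admissible and that $P_{2n}(U_1)=P_{2n}(U)$.

3) By iteration, we obtain $2^jn$-admissible sets $U_j$, with $U_0=U$, and projections $\Pi_j=P_{2^jn}(U_j)$ such that
$$\|\Pi_{j+1}-\Pi_j\|\le e^{-\gamma2^jn/2}.$$
They converge in norm to a projection $P$ with $\|P-P_n(U)\|\le2e^{-\gamma n/2}$. Two projections at distance less than one have equal rank. So $P$ and all the $\Pi_j$ have the same finite rank $s$.

The sections $J_j=J_{\Lambda_{2^jn}}$ are uniformly bounded, commute with $\Pi_j$, and converge strongly to $J$. Hence $JP=PJ$. Moreover, $q_j(J_j)\Pi_j=0$ for a monic polynomial $q_j$ of degree $s$ with all its zeros in $K$. Along a subsequence we get $q(J)P=0$ for another such polynomial $q$. Thus $\operatorname{Ran}P$ is spanned by generalized eigenvectors with eigenvalues in $K$. By Theorem 6, these are eigenvectors. ∎

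### 4.3. The completeness theorem

**Theorem 10.** *Assume (A). Then the following claims hold almost surely.*

i) *The eigenvectors of $J$ are complete in $\ell^2(\mathbb Z)$.*

ii) *Every eigenvalue is algebraically simple, and its eigenvector satisfies $\sum_x\psi(x)^2\ne0$.*

iii) *For every eigenvalue $z$ and its eigenvector $\psi$,*
$$\lim_{|x|\to\infty}\frac1{|x|}\log\big(|\psi(x)|+|\psi(x+1)|\big)=-L(z)<0.$$

iv) *The closure of the point spectrum is $\operatorname{supp}\nu$, and*
$$\frac1{2N+1}\sum_{k:\,|x_k|\le N}\delta_{z_k}\to\nu\quad\text{weakly as }N\to\infty.$$

*Proof.* 1) We prove that $\mu(O)\ge\nu(O)$ for every open $O\subset\mathbb C\setminus\mathcal E$. Choose an open set $O'$ and a compact set $K$ with $\overline{O'}\subset\operatorname{int}K\subset K\subset O$. Fix $A\ge2$, use the notation of Subsection 4.2, and let $n$ be large. Put
$$Z_1=\sigma(\Lambda_n)\cap O',\qquad Z_2=\{\zeta\in\sigma(\Gamma_n):\operatorname{dist}(\zeta,O')\le4r_n\}.$$
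Choose a good radius for $Z_1\cup Z_2$. Let $W$ and $U$ be the unions of the discs of this radius centred in $Z_1$ and $Z_2$, respectively. Then $U$ is $n$-admissible.

Put $Y=W\setminus\overline U$. Every $z\in\overline Y$ is at distance at least $r_n$ from $\sigma(\Gamma_n)$. Indeed, a closer eigenvalue would belong to $Z_2$, and then $z$ would lie in $U$. Hence $G_{\Gamma_n}$ is holomorphic near $\overline Y$ and obeys Proposition 3(ii) on $\overline Y$.

Let $I_n=[-(A-1)n,(A-1)n]$. Integrating (4), for $\Gamma_n\subset\Lambda_n$, over $\partial Y$ shows that the entries of $P_n(Y)$ in the rows indexed by $I_n$ are $O(e^{(2\varepsilon-\gamma)n})$. By symmetry,
$$\|P_n(Y)v\|\le e^{-\gamma n/2}\|v\|,\qquad v\in\ell^2(I_n).\tag{17}$$

Let $N_n$ be the number of eigenvalues of $J_{\Lambda_n}$ in $O'$, counted with multiplicity. Since $|\Lambda_n\setminus I_n|=8n$, the space
$$\mathcal V=\operatorname{Ran}P_n(W)\cap\ell^2(I_n)$$
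has dimension at least $N_n-8n$. For $v\in\mathcal V$,
$$v=P_n(W\cap U)v+P_n(Y)v=P_n(U)v+P_n(Y)v.$$
By (17) and Proposition 9, we get $\operatorname{dist}(v,\mathcal M(O))\le3e^{-\gamma n/2}\|v\|$. Let $Q$ be the orthogonal projection onto $\mathcal M(O)$. Completing an orthonormal basis of $\mathcal V$ to one of $\ell^2(I_n)$, we obtain
$$\sum_{x\in I_n}\langle e_x,Qe_x\rangle\ge(1-9e^{-\gamma n})(N_n-8n).$$
This holds with probability tending to one. By (GK) and stationarity, $\liminf\mathbb EN_n/|\Lambda_n|\ge\nu(O')$. Taking expectations and dividing by $|I_n|$ therefore gives
$$\mu(O)\ge\frac{(A+3)\nu(O')-4}{A-1}.$$
Now let $A\to\infty$, and let $O'$ increase to $O$.

2) Since $\nu(\mathcal E)=0$, outer regularity gives $\mu\ge\nu$ on all Borel sets. As $\mu(\mathbb C)\le1$, we conclude that $\mu=\nu$. In particular, $\operatorname{Dim}\mathcal M(\mathbb C)=1$, which proves (i).

An eigenvector $\psi$ with eigenvalue in $\mathcal E$ would satisfy $\psi\cdot\psi_k=0$ for all $k$, contradicting the completeness of the $\psi_k$. So no eigenvalue lies in $\mathcal E$. Claims (ii) and (iii) now follow from Theorem 6 and Proposition 4.

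Finally, (15) and the ergodic theorem give the weak convergence in (iv). Formula (15) also shows that almost surely no eigenvalue lies outside $\operatorname{supp}\nu$. ∎

**Remark 11.** Let $X$ be the matrix with columns $c_k\psi_k$, where $c_k>0$ tends to zero fast enough, and let $D=\operatorname{diag}(z_k)$. Then $JX=XD$ and $X^TJ=DX^T$. By (i) and (ii), the bounded operators $X$ and $X^T$ are injective and have dense range. Thus $J$ is quasi-similar to a diagonal operator with distinct entries.

## 5. Similarity to a normal operator

We now determine when the diagonalizing transformation can be chosen boundedly invertible. The argument examines the periodic matrices which occur locally inside $J$.

### 5.1. Preliminaries

A *word* is a finite sequence of points of the support. Almost surely, every word occurs in $J$ up to an arbitrarily small error. In this subsection we fix such a realization, and we suppose that $J=XNX^{-1}$ with $N$ normal.

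The first lemma is a discrete relative of a condition of Gesztesy and Tkachenko [9] for Hill operators. We need it uniformly in the period.

**Lemma 12.** *There is $c>0$ with the following property. If $\Delta(z)$ is the trace of the transfer matrix of a word of length $p\ge3$, then*
$$|\Delta'(z)|\ge cp\sqrt{4-\Delta(z)^2}\qquad\text{whenever }\Delta(z)\in(-2,2).$$

*Proof.* Repeat the word periodically. On sequences of the form $e^{i\theta x/p}v(x)$ with $v$ of period $p$, the periodic matrix acts on $v$ as a $p\times p$ matrix $J(\theta)$, and $\|\partial_\theta J(\theta)\|\le C/p$. For all but finitely many $\theta\in(0,\pi)$, the equation $\Delta(z)=2\cos\theta$ has $p$ distinct roots $z_j$, and these are the eigenvalues of $J(\theta)$. Let $u_j$ be the corresponding Floquet solutions.

Choose an interval on which $J$ agrees, up to $1/m$, with $m$ periods of the word. Let $u_j^{(m)}$ be $m^{-1/2}u_j$, translated and restricted to this interval. Then $\|(J-z_j)u_j^{(m)}\|\to0$ as $m\to\infty$. Since $N$ is normal and the $z_j$ are distinct, the vectors $X^{-1}u_j^{(m)}$ are asymptotically orthogonal. Also, $\|\sum_jc_ju_j^{(m)}\|$ equals the norm of $\sum_jc_ju_j$ over one period. It follows that the eigenprojections $P_j$ of $J(\theta)$ have norm at most $\|X\|\|X^{-1}\|$.

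Therefore $|dz_j/d\theta|=|\operatorname{tr}(P_j\partial_\theta J(\theta))|\le C/p$. Since $\Delta'(z_j)\,dz_j/d\theta=-2\sin\theta$, the claim holds for these $\theta$. It extends to the remaining ones by continuity. ∎

Replacing $J$ by $(J-\lambda)/w$, where $(\lambda,w)$ is a point of the support, we may assume that the support contains $(0,1)$. Put $z=\zeta+\zeta^{-1}$. In the basis $(\zeta,1)^T,(\zeta^{-1},1)^T$, the transfer matrix of the letter $(0,1)$ is $D=\operatorname{diag}(\zeta,\zeta^{-1})$.

**Lemma 13.** *Let $|\zeta|=1$, with $\zeta$ not a root of unity. Let $S=\begin{pmatrix}a&b\\c&d\end{pmatrix}$ be the transfer matrix of a word in this basis, and suppose that $abcd\ne0$. Then $d=\bar a$.*

*Proof.* 1) Fix $\tau\in(-1,1)$ and $\beta\in\mathbb R$. An irrational rotation visits every arc with bounded gaps. So we can choose $\ell_1,\ell_2\to\infty$ such that, with $\ell=\ell_1+\ell_2$,
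$$(\ell_1-\ell_2)/\ell\to\tau,\qquad\zeta^{\ell_1}\to e^{i\beta/2},\qquad\zeta^{\ell_2}\to e^{-i\beta/2}.$$
The word with transfer matrix $D^{\ell_2}SD^{\ell_1}S$ has trace
$$a^2\zeta^\ell+d^2\zeta^{-\ell}+bc\left(\zeta^{\ell_1-\ell_2}+\zeta^{\ell_2-\ell_1}\right).$$
Evaluate this trace at $\zeta e^{i\xi/\ell}$ in place of $\zeta$. It converges, locally uniformly in $\xi\in\mathbb C$, to the nonconstant function
$$\Delta_\infty(\xi)=a^2e^{i\xi}+d^2e^{-i\xi}+2bc\cos(\beta+\tau\xi).$$
By Hurwitz's theorem and Lemma 12, $\Delta_\infty$ has no critical value in $(-2,2)$.

2) Write $a/d=e^{i\phi}$ with $\phi\in\mathbb C$. Put $s=\xi+\phi$ and $\beta=\pi+x+\tau\operatorname{Re}\phi$, where $x$ is real. Then
$$\Delta_\infty=2ad\cos s-2bc\cos(\tau s+y),\qquad y=x-i\tau\operatorname{Im}\phi.$$
For $\tau=y=0$, the point $s=0$ is a nondegenerate critical point. The nearby critical value $V(\tau,y)$ is therefore holomorphic near $(0,0)$, and it is even in $y$. Since $ad-bc=1$, we have $V(\tau,0)=2$ and $V(0,y)=2+2bc(1-\cos y)$. Hence
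$$V(\tau,y)=2+y^2h(\tau,y),$$
where $h$ is holomorphic and $h(0,0)=bc\ne0$.

If $\operatorname{Im}\phi\ne0$, the map $(x,\tau)\mapsto y\sqrt{h(\tau,y)}$ is a local diffeomorphism from $\mathbb R^2$ to $\mathbb C$ at the origin. It takes small nonzero imaginary values, and these give $V\in(-2,2)$. If $bc<0$, the same happens for $\tau=0$ and small $x\ne0$. Both cases are excluded by part 1), so
$$|a|=|d|,\qquad bc\notin(-\infty,0).\tag{18}$$

3) For all but finitely many $j$, the matrix $SD^jS$ has no zero entry. Applying (18) to it gives
$$|a^2\zeta^j+bc\,\zeta^{-j}|=|bc\,\zeta^j+d^2\zeta^{-j}|.$$
The powers $\zeta^j$ are dense in the circle, so squaring and comparing coefficients yields $a^2\overline{bc}=bc\,\bar d^2$. Multiply by $d^2$ and use $|a|=|d|$. It follows that $ad\,\overline{bc}=|ad|^2-ad$ is real. So $ad$ is real, and $ad>1$ by (18). Together with $|a|=|d|$, this gives $d=\bar a$. ∎

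### 5.2. The similarity theorem

**Theorem 14.** *Assume (A). Almost surely, the following claims are equivalent.*

i) *The normalized eigenvectors of $J$ form a Riesz basis.*

ii) *The operator $J$ is similar to a normal operator.*

iii) *There are $\lambda\in\mathbb C$ and $w\ne0$ such that the support of $(\lambda_0,w_0)$ lies in $(\lambda+w\mathbb R)\times w\mathbb R$, so that $(J-\lambda)/w$ is self-adjoint.*

*Proof.* Claim (iii) implies (i) by Theorem 10, and (i) clearly implies (ii).

Assume (ii), and normalize as above. Let $(v,t)$ be a point of the support with $(v,t^2)\ne(0,1)$. For this one-letter word, a direct computation gives
$$a(\zeta)=\frac{\zeta^2-v\zeta-t^2}{t(\zeta-\zeta^{-1})},\qquad d(\zeta)=a(\zeta^{-1}),\qquad bc=\frac{(1-t^2)^2+v^2-v(1-t^2)z}{t^2(4-z^2)}.$$
None of these rational functions vanishes identically. By Lemma 13, $a(\bar\zeta)=\overline{a(\zeta)}$ for infinitely many $\zeta$ on the unit circle. Hence the polynomial $(\zeta^2-v\zeta-t^2)/t$ has real coefficients, and so $t$ and $v$ are real. This is (iii). ∎

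## 6. The non-symmetric case and examples

Let $(a_x,\lambda_x,c_x)$ be independent and identically distributed, with compact support in $(\mathbb C\setminus\{0\})\times\mathbb C\times(\mathbb C\setminus\{0\})$. Suppose that $(\lambda_0,a_0c_0)$ is not almost surely constant. Define
$$(Hu)(x)=a_{x-1}u(x-1)+\lambda_xu(x)+c_xu(x+1),\qquad g=\tfrac12\,\mathbb E\log|a_0/c_0|.$$
Let $J$, $L$, and $\nu$ correspond to $w_x=\sqrt{a_xc_x}$, with a fixed branch of the square root.

**Theorem 15.** *Almost surely, the eigenvalues of $H$ outside the level set $\{L=|g|\}$ are exactly the eigenvalues of $J$ in $\{L>|g|\}$. They are algebraically simple, and their eigenvectors decay exponentially. The closed span $\mathcal M_H$ of these eigenvectors satisfies*
$$\operatorname{Dim}\mathcal M_H=\nu(\{L>|g|\}).$$
*In particular, they are complete if and only if $\nu(\{L\le|g|\})=0$. If $g=0$, they are complete, and $H$ has no other eigenvalues.*

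*Proof.* For a fixed $z$, the space $\operatorname{Ker}(H-z)$ is covariant, so its expected dimension is zero or infinite. Its dimension is at most two. Hence almost surely no point of $\mathcal E$ is an eigenvalue of $H$.

Put $s(0)=1$ and $s(x+1)=s(x)a_x/w_x$. Then $x^{-1}\log|s(x)|\to g$ as $x\to\pm\infty$. A sequence $u$ solves $Ju=zu$ if and only if $\varphi=su$ solves $H\varphi=z\varphi$. In that case $u/s$ solves the transposed equation.

Suppose that $0\ne su\in\ell^2(\mathbb Z)$ and $z\notin\mathcal E$. Then $|u(x)|\le e^{-gx+o(|x|)}$. If $L(z)<|g|$, this contradicts (9). If $L(z)>|g|$, Proposition 4 shows that $u$ is an eigenvector of $J$.

Conversely, if $L(z_k)>|g|$, then
$$\varphi_k=\frac{s\,\psi_k}{s(x_k)},\qquad\chi_k=\frac{s(x_k)\,\psi_k}{(\psi_k\cdot\psi_k)\,s}$$
are exponentially decaying eigenvectors of $H$ and $H^T$. They form a covariant family with $\varphi_k\cdot\chi_l=\delta_{kl}$. The relation $\varphi_k\cdot\chi_k=1$ excludes Jordan chains. Lemma 7, formula (15), and the equality $\mu=\nu$ give the mean dimension. The last claim follows from $\{L=0\}\subset\mathcal E$. ∎

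For $g\ne0$, the theorem makes no claim about eigenvalues on the critical set $\{L=|g|\}$.

**Example 16.** Let $w_x=1$, and let $\lambda_x$ take the values $0$ and $v\in\mathbb C\setminus\{0\}$ with positive probabilities. This is the complex Anderson–Bernoulli model. For every $v$, its eigenvalues are almost surely simple, and its eigenvectors are exponentially localized and complete. After normalization they form a Riesz basis exactly when $v$ is real.

**Example 17.** The Feinberg–Zee matrix [7] has $\lambda_x=0$, $c_x=1$, and independent random signs $a_x$. Its spectrum almost surely contains the unit disc [4]. Here $|s(x)|=1$, so $H$ is unitarily equivalent to $J$ with $w_x\in\{1,i\}$. By Theorem 10, it has a complete system of exponentially decaying eigenvectors with simple eigenvalues. By Theorem 14, it is not similar to any normal operator.

**Example 18.** The Hatano–Nelson operator [13] has $a_x=e^g$ and $c_x=e^{-g}$. We allow any bounded nonconstant random potential, real or complex. The function $L$ and the measure $\nu$ do not depend on $g$. As $|g|$ grows, an eigenvalue $z_k$ stays fixed while $|g|<L(z_k)$ and is absent once $|g|>L(z_k)$. The mean dimension of $\mathcal M_H$ decreases from one at $g=0$ to zero for $|g|\ge\sup_{\operatorname{supp}\nu}L$.

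## References

[1] Y. Benoist, J.-F. Quint, *Random Walks on Reductive Groups*, Springer, 2016.

[2] V. Bucaj, D. Damanik, J. Fillman, V. Gerbuz, T. VandenBoom, F. Wang, Z. Zhang, *Localization for the one-dimensional Anderson model via positivity and large deviations for the Lyapunov exponent*, Trans. Amer. Math. Soc. 372 (2019).

[3] R. Carmona, A. Klein, F. Martinelli, *Anderson localization for Bernoulli and other singular potentials*, Comm. Math. Phys. 108 (1987).

[4] S. N. Chandler-Wilde, R. Chonchaiya, M. Lindner, *Eigenvalue problem meets Sierpinski triangle: computing the spectrum of a non-self-adjoint random operator*, Oper. Matrices 5 (2011).

[5] E. B. Davies, *Spectral properties of random non-self-adjoint matrices and operators*, Proc. R. Soc. Lond. A 457 (2001).

[6] H. von Dreifus, A. Klein, *A new proof of localization in the Anderson tight binding model*, Comm. Math. Phys. 124 (1989).

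[7] J. Feinberg, A. Zee, *Non-Hermitian localization and delocalization*, Phys. Rev. E 59 (1999).

[8] H. Furstenberg, *Noncommuting random products*, Trans. Amer. Math. Soc. 108 (1963).

[9] F. Gesztesy, V. Tkachenko, *A criterion for Hill operators to be spectral operators of scalar type*, J. Anal. Math. 107 (2009).

[10] I. Ya. Goldsheid, B. A. Khoruzhenko, *The Thouless formula for random non-Hermitian Jacobi matrices*, Israel J. Math. 148 (2005); arXiv:math-ph/0312022.

[11] I. Goldsheid, S. Sodin, *Real eigenvalues in the non-Hermitian Anderson model*, Ann. Appl. Probab. 28 (2018).

[12] U. Haagerup, H. Schultz, *Invariant subspaces for operators in a general II₁-factor*, Publ. Math. IHÉS 109 (2009).

[13] N. Hatano, D. R. Nelson, *Localization transitions in non-Hermitian quantum mechanics*, Phys. Rev. Lett. 77 (1996).

[14] S. Jitomirskaya, X. Zhu, *Large deviations of the Lyapunov exponent and localization for the 1D Anderson model*, Comm. Math. Phys. 370 (2019).

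[15] H. Kunz, B. Souillard, *Sur le spectre des opérateurs aux différences finies aléatoires*, Comm. Math. Phys. 78 (1980).

[16] R. Lyons, Y. Peres, *Probability on Trees and Networks*, Cambridge University Press, 2016.

[17] M. Michelen, O. Yakir, *Limit law for root separation in random polynomials*, arXiv:2505.02723.

[18] F. Štampach, *The characteristic function for complex doubly infinite Jacobi matrices*, arXiv:1702.07496.
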